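\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem*{ques}{Question}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\OO}{\mathcal{O}}

\title[Positive Quaternion K\"ahler Geometry without symmetry]{Positive Quaternion K\"ahler Orbifolds and $3$-Sasakian Manifolds with Minimal Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

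\begin{document}

\begin{abstract}
We construct infinitely many homotopy types of closed simply-connected $3$-Sasakian $7$-manifolds whose only Killing fields are the Reeb fields. In every dimension $4n$ we also obtain a compact simply-connected Positive Quaternion K\"ahler Orbifold with finite isometry group. The cones over the $7$-manifolds are isolated symplectic singularities with trivial local fundamental group and without Hamiltonian circle actions.
\end{abstract}

\maketitle

\section*{Introduction}

A complete Riemannian manifold with holonomy in $\Sp(n)\Sp(1)$ and positive scalar curvature is called a Positive Quaternion K\"ahler Manifold. LeBrun and Salamon \cite{LS} conjectured that all of these are symmetric. The classical strategy starts by producing Killing fields. Using the index theorem, Salamon \cite{Sa} showed that the isometry group has dimension at least $5$ in dimension $12$ and at least $8$ in dimension $16$. Amann \cite{Am} obtained Killing fields in dimension $20$ under topological hypotheses, and he showed that a large isometry group determines the manifold. The conjecture was then settled in dimensions $12$ and $16$ in \cite{BW} and up to dimension $56$ in \cite{DGLS}. The recent preprints \cite{OAI} and \cite{HLW} give proofs in all dimensions.

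The theory extends beyond manifolds. Every compact $3$-Sasakian manifold is the total space of an $\Sp(1)$- or $\mathbf{SO}(3)$-orbibundle over a Positive Quaternion K\"ahler Orbifold, and in this setting inhomogeneous examples abound. They include the quotients of Galicki--Lawson \cite{GL} and Boyer--Galicki--Mann \cite{BGM}, the toric $7$-manifolds with arbitrary second Betti number \cite{BGMR}, the non-toric examples of \cite{BGP}, and the manifolds over Hitchin's orbifolds \cite{Hi}, \cite{GWZ}. All of these have a positive-dimensional automorphism group. So the first step of the classical strategy remains as a question.

\begin{ques}
Does every compact simply-connected $3$-Sasakian manifold, or every compact simply-connected Positive Quaternion K\"ahler Orbifold, admit a one-parameter group of automorphisms?
\end{ques}

Simple connectivity is meant in the orbifold sense. It is essential, since symmetry is easily destroyed by dividing out a finite group. We answer both parts of the question in the negative. The three Reeb fields of a $3$-Sasakian manifold are always Killing, so the isometry groups in our main result are as small as possible.

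\begin{main}\label{theoA}
For every positive multiple $k$ of $3$ there is a closed simply-connected $3$-Sasakian $7$-manifold $S_k$ with
\[
\dim\Isom(S_k)=3 .
\]
It is a rational homology sphere, and $H^*(S_k;\zz)$ has $p$-torsion for every odd prime $p$ dividing $k$. In particular, the $S_k$ realise infinitely many homotopy types.
\end{main}

To our knowledge these are the first simply-connected $3$-Sasakian manifolds with finite automorphism group. The same construction shows that Salamon's bounds have no counterpart for orbifolds in any dimension.

\begin{main}\label{theoB}
For every $n\geq 1$ there is a compact Positive Quaternion K\"ahler Orbifold of dimension $4n$ with trivial orbifold fundamental group and finite isometry group.
\end{main}

Beauville \cite{Be} asked for isolated symplectic singularities with trivial local fundamental group other than the closures of minimal nilpotent orbits. Examples were found by Bellamy, Bonnaf\'e, Fu, Juteau, Levy and Sommers \cite{BB} and by Namikawa \cite{Na}. They carry Hamiltonian actions of $\SL_2(\cc)$ or of a torus. The cones over the $S_k$ are of a different kind.

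\begin{main}\label{theoC}
There are infinitely many pairwise non-isomorphic isolated symplectic singularities of complex dimension $4$ which are $\qq$-factorial, have trivial local fundamental group, and admit no non-trivial circle action preserving the symplectic form.
\end{main}

We start from a hyperk\"ahler cone $Y$ with an action of $\Sp(1)$, multiply it by the representation
\[
W=\Sym^3\cc^2\oplus\cc^2\cong\hh^3
\]
and take the hyperk\"ahler quotient by $\Sp(1)$. The dimension does not change. The symmetry of $Y$ is used up, and $W$ brings in no new one. The work lies in proving that the quotient has neither hidden Killing fields nor hidden coverings. Such coverings do occur in general: the quotient of $(\cc^2)^{\oplus5}$ by $\Sp(1)$ is the cone over $\rr\mathbf{P}^7$. We exclude them by exhibiting the complex zero level as a bundle of affine conics, by means of the Hessian of binary cubics.

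The quotient construction is due to \cite{HKLR}, \cite{GL} and \cite{BGM}, and products of cones go back to Swann \cite{Sw}. For linear actions, normality of the complex zero level is studied in \cite{HSS}. Our argument for the fundamental group is a case of a lemma of Nori \cite{No}. The preprints on the LeBrun--Salamon conjecture are not used. We obtain smooth examples in dimension $7$ only, and the question stays open for $3$-Sasakian manifolds of dimension at least $11$.

\medskip
\noindent\textbf{Structure of the article.} Section \ref{sec1} collects the facts we need on $3$-Sasakian geometry and on Hitchin's examples. Section \ref{sec2} treats binary cubics and the cones $Y$ which enter the construction. In section \ref{sec3} we study the quotient and prove theorem \ref{theoB}. Section \ref{sec4} deals with the topology of the smooth examples and completes the proof of theorem \ref{theoA}. Theorem \ref{theoC} is derived in section \ref{sec5}.

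\section{Positive Quaternion K\"ahler Orbifolds and their cones}\label{sec1}

The general reference for this section is \cite[Chapters 12 and 13]{BG}. A Riemannian manifold or orbifold $P^{4m-1}$ is \emph{$3$-Sasakian} if its metric cone is hyperk\"ahler. Write $I,J,K$ for the complex structures, $r$ for the radius and $E=r\partial_r$. The Reeb fields $IE,JE,KE$ generate a locally free isometric action of a group $R\cong\Sp(1)$. We denote by $T_R$ the circle generated by $IE$.

If $P$ is compact and $m\geq2$, then $M=P/R$ is a Positive Quaternion K\"ahler Orbifold of dimension $4m-4$. (In dimension $4$ this means self-dual Einstein with positive scalar curvature.) An \emph{automorphism} of $P$ is an isometry whose extension to the cone preserves $I$, $J$ and $K$. Every Killing field of $M$ lifts to an infinitesimal automorphism of $P$.

An infinitesimal automorphism $\xi$ has the moment map
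\begin{equation}\label{eqmu}
\mu_I^\xi=\tfrac12\langle\xi,IE\rangle,\qquad d\mu_I^\xi=-\langle I\xi,\cdot\,\rangle ,
\end{equation}
and likewise for $J$ and $K$. Holomorphic objects always refer to $I$. The function $\nu^\xi=\mu_J^\xi+i\mu_K^\xi$ is holomorphic and homogeneous of degree $2$. By \eqref{eqmu} it vanishes identically only if $\xi=0$.

\begin{theo}\label{facts}
Let $P$ be a closed connected $3$-Sasakian manifold of dimension $4m-1\geq7$.
\begin{enumerate}
\item The third Betti number of $P$ vanishes.
\item Unless $P$ has constant curvature, every Killing field of $P$ is the sum of a linear combination of the Reeb fields and an infinitesimal automorphism.
\item Let $A_d$ be the space of holomorphic functions of degree $d$ on the cone, and let $A=\bigoplus_{d\geq0}A_d$. Then $Y=\Spec A$ is a normal affine variety, and the cone is $Y^\circ=Y\setminus\{0\}$. The variety $Y$ has symplectic singularities and is therefore Cohen--Macaulay.
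\item The class group satisfies $\Cl(Y)\otimes\qq\cong H^2(P;\qq)$.
\end{enumerate}
\end{theo}

\begin{proof}
The first item is proved in \cite{GS} and the second one in \cite[Chapter 13]{BG}. For the third one see \cite{vC} and \cite[\S1]{Be}. For the last one note that $P/T_R$ is a Fano orbifold, so its rational class group equals its second rational cohomology. Both $\Cl(Y)\otimes\qq$ and $H^2(P;\qq)$ arise from this space by dividing out the polarisation.
\end{proof}

Suppose that $F=\Sp(1)$ acts on $P$ by automorphisms, and let $\mathfrak f$ be its Lie algebra. The moment map $\mu=(\mu_I,\mu_J,\mu_K)\colon Y^\circ\to\mathfrak f^*\otimes\rr^3$ is $(F\times R)$-equivariant. We set $\mu(0)=0$. The action extends to an algebraic action of $G=\SL_2(\cc)$ on $Y$, and $\nu=\mu_J+i\mu_K$ is $G$-equivariant. At a point of $Y^\circ$ the rank of $d\nu$ equals the dimension of the $G$-orbit. We fix a maximal torus $T_F\subset F$ with generator $\tau$.

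The next two lemmas apply to any hyperk\"ahler cone with such an action, compactness of the link being irrelevant.

\begin{lemma}\label{dim16}
If $F$ acts locally freely at a point $x\neq0$ with $\mu(x)=0$, then the cone has real dimension at least $16$.
\end{lemma}

\begin{proof}
By \eqref{eqmu} and equivariance, the spaces $\mathfrak fx$, $I\mathfrak fx$, $J\mathfrak fx$, $K\mathfrak fx$ are orthogonal to each other and to $E$. They span a quaternionic subspace of real dimension $12$ which does not contain $E$.
\end{proof}

\begin{lemma}\label{slope}
Let $x\neq0$ be fixed by the circle $\{(z^a,z^b)\}\subset T_F\times T_R$, where $ab\neq0$. Then $\mu_I(x)$ vanishes on $\tau^\perp$, and
\[
\mu_I^\tau(x)=-\frac{b}{2a}\,|x|^2 .
\]
If $|a|\neq|b|$, then $\nu(x)=0$.
\end{lemma}

\begin{proof}
We have $a\tau+bIE=0$ at $x$, which gives the formula. The map $\mu_I$ is $T_R$-invariant, so $\mu_I(x)$ is fixed by $T_F$. The circle acts on the target of $\nu$ with weights $2b$ and $2b\pm2a$, and it fixes $\nu(x)$.
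\end{proof}

The input for theorem \ref{theoA} is the following result. The metrics are due to Hitchin \cite{Hi}. Their smoothness on the total space, the group diagrams and the topology are due to Grove, Wilking and Ziller \cite{GWZ}.

\begin{theo}\label{hitchin}
For every $k\geq1$ there is a closed $2$-connected $3$-Sasakian $7$-manifold $P_k$ with $\pi_3(P_k)\cong\zz_k$ on which $F=\Sp(1)$ acts by automorphisms, such that $F\times R$ acts with cohomogeneity one. The principal isotropy group $H$ is a diagonally embedded quaternion group of order $8$. The singular isotropy groups are $K_0^-H$ and $K_0^+H$, where the identity components $K_0^\mp$ are conjugate to the circles
\[
C_-=\{(z,z)\},\qquad C_+=\{(z^a,z^b)\},\qquad \{a,b\}=\{1-2k,\,1+2k\},
\]
in $T_F\times T_R$.
\end{theo}

The order of $a$ and $b$ will play no role. We write $Y_k$ for the cone over $P_k$. As $H$ is a $2$-group, every element of odd order with a fixed point on $P_k$ is conjugate into $C_-$ or $C_+$.

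\section{Preparations}\label{sec2}

\subsection{Binary cubics}

Let $V_j$ be the $G$-module of binary forms of degree $j$ in variables $\alpha,\beta$. We identify the target of $\nu$ with $V_2$ and write $\Delta$ for the discriminant on $V_2$. For odd $j$ the module $V_j$ is quaternionic. It is thus a flat hyperk\"ahler cone on which $F$ acts by automorphisms and $T_R$ acts by complex scalars. The torus $T_F$ has the weights $j,j-2,\dots,-j$, so $F$ acts locally freely away from $0$.

Set $W=V_3\oplus V_1$. An equivariant quadratic map $V_j\to V_2$ is unique up to a scalar. After rescaling coordinates, the complex moment map of $W$ is therefore
\[
\nu_W(f,v)=h(f)+v^2,
\]
where $h$ is the Hessian: for $f=f_0\alpha^3+3f_1\alpha^2\beta+3f_2\alpha\beta^2+f_3\beta^3$,
\[
h(f)=(f_0f_2-f_1^2)\,\alpha^2+(f_0f_3-f_1f_2)\,\alpha\beta+(f_1f_3-f_2^2)\,\beta^2 .
\]

\begin{lemma}\label{hess}
The Hessian has the following properties.
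\begin{enumerate}
\item The fibre $h^{-1}(0)$ is the two-dimensional cone of cubes. Away from it, $h$ is a submersion onto $V_2\setminus\{0\}$.
\item Over $\{\Delta\neq0\}$ the map $h$ is a fibre bundle with fibre $\cc^*$.
\item Over the non-zero squares, $h$ is the composition of a bundle of affine lines over $V_1\setminus\{0\}$ with the map $v'\mapsto v'^2$.
\item Let $q_s=-\alpha^2+s\beta^2$. For every $\varepsilon>0$ the preimage of $\{q_s:|s|<\varepsilon\}$ is simply-connected.
\end{enumerate}
\end{lemma}

\begin{proof}
The description of $h^{-1}(0)$ is classical. A cubic which is not a cube has finite stabiliser, so the moment map $h$ has rank $3$ there. The group $G\times\cc^*$ is transitive on $\{\Delta\neq0\}$, and
\[
h^{-1}(\alpha\beta)=\{f_1=f_2=0,\ f_0f_3=1\}.
\]
The group $G$ is transitive on the non-zero squares. The cubics whose Hessian is a non-zero multiple of $\alpha^2$ are the $f=f_0\alpha^3+3f_1\alpha^2\beta$ with $f_1\neq0$. For these $h(f)=(if_1\alpha)^2$, and $f\mapsto if_1\alpha$ is equivariant for the stabiliser of the line $\cc\alpha$. This proves (1), (2) and (3).

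If $h(f)=h_0\alpha^2+h_1\alpha\beta+h_2\beta^2$, then
\[
f_0h_2-f_1h_1+f_2h_0=0=f_1h_2-f_2h_1+f_3h_0 .
\]
Hence $h(f)=q_s$ is equivalent to $f_2=sf_0$, $f_3=sf_1$ and $f_1^2-sf_0^2=1$. The preimage of the whole line $\{q_s\}$ is thus the smooth irreducible surface
\[
\Sigma=\{(f_0,f_1,s):f_1^2-sf_0^2=1\}.
\]
The map $(f_0,t)\mapsto\big(f_0,\,1+f_0^2t,\,t(2+f_0^2t)\big)$ identifies $\cc^2$ with the complement of the line $\{f_0=0,\ f_1=-1\}$. So $\Sigma$ is simply-connected. The scaling $(f_0,f_1,s)\mapsto(\lambda^{-1}f_0,f_1,\lambda^2s)$ with $0<\lambda\leq1$ preserves $\{|s|<\varepsilon\}$, and for small $\lambda$ it moves any given compact set into this region. This gives (4).
\end{proof}

\subsection{Admissible cones}

Let $\lambda\colon\cc^*\to G$ be the complexification of $T_F$. For a cone $Y$ set
\[
Y_+=\{y\in Y:\ \lim_{z\to0}\lambda(z)y=0\}.
\]
This is a closed subvariety which is invariant under a Borel subgroup of $G$.

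\begin{defi}\label{adm}
Let $P$ be a closed simply-connected $3$-Sasakian manifold of dimension $4m-1\geq7$ on which $F$ acts locally freely by automorphisms. Its cone $Y=\Spec A$ is \emph{admissible} if
\begin{enumerate}
\item[(a)] $\Delta\circ\nu_Y$ does not vanish identically,
\item[(b)] $\dim_\cc Y_+\leq m$,
\item[(c)] $A_2^G=0$, and $A_1$ contains no copy of $V_1$ or $V_3$.
\end{enumerate}
\end{defi}

\begin{prop}\label{examples}
The cones $V_{2m-1}$ for $m\geq3$ and the cones $Y_k$ for $k\geq2$ are admissible.
\end{prop}

\begin{proof}
For $V_{2m-1}$ the moment map of $\alpha^{2m-1}+\beta^{2m-1}$ is a non-zero multiple of $\alpha\beta$, and $Y_+$ is the sum of the $m$ positive weight spaces. Condition (c) holds since the module is irreducible, has no invariant symmetric form, and differs from $V_1$ and $V_3$.

Now let $Y=Y_k$, so that $m=2$. The group $F$ meets all conjugates of $C_\pm$ in finite groups, so it acts locally freely.

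(a) Take $y\neq0$ fixed by $C_+$. By lemma \ref{slope} we have $\mu_I(y)\neq0$ and $\mu_J(y)=\mu_K(y)=0$. Moving $y$ by an element of $R$ we obtain a point with $\mu_J\neq0$ and $\mu_K=0$. There $\nu$ is a non-zero element of $\mathfrak f^*$, hence has non-zero discriminant.

(b) The set $Y_+$ lies in the $G$-invariant hypersurface $\{\Delta\circ\nu_Y=0\}$. A three-dimensional component of $Y_+$ would be a component of this hypersurface, hence $G$-invariant. Applying the Weyl element, we see that each of its points would tend to $0$ both for $z\to0$ and for $z\to\infty$. In an affine cone only $0$ does so.

(c) A non-zero element of $A_1$ is harmonic, so it restricts to an eigenfunction on $P_k$ with eigenvalue $7$. As $\operatorname{Ric}=6$, Obata's theorem would make $P_k$ a round sphere, contradicting $\pi_3(P_k)\neq0$. So $A_1=0$.

Let $\varphi\in A_2^G$. It has weight $2$ under $T_R$, and it is annihilated by the field $JE+iKE$, which has type $(0,1)$ and is a root vector of $R$. Thus $\varphi$ is an extremal weight vector and lies in the isotypic component of the adjoint representation of $R$. So $\varphi$ is a component of an $F$-invariant and $R$-equivariant map $P_k\to\cc^3$. At a principal point the value of this map is fixed by a quaternion subgroup of $R$. Such a subgroup fixes no non-zero vector of the adjoint representation. Hence $\varphi=0$.
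\end{proof}

\section{The quotient and the proof of theorem B}\label{sec3}

In this section $Y$ is an admissible cone of complex dimension $2m$. Dimensions of varieties are complex dimensions.

Let $V$ be one of $V_1$ and $W$. On $Y\times V$ the moment maps of the two factors add up. Put
\[
L_V=\mu^{-1}(0)\setminus\{0\},\qquad N_V=\nu^{-1}(0),\qquad \rho(y,w)=|y|^2+|w|^2 .
\]
Lemma \ref{dim16}, applied to $V$, shows that
\begin{equation}\label{ynonzero}
L_V\subset Y^\circ\times V .
\end{equation}
The action of $F$ on this manifold is locally free. Let $N_V^u$ be the set of points of $N_V$ whose $G$-orbit has $0$ in its closure. It is Zariski closed, and we denote its complement by $N_V^s$.

\begin{lemma}\label{KN}
We have $N_V^s=G\cdot L_V$. This set is smooth of dimension $2m+\dim V-3$ or empty. It is diffeomorphic to $L_V\times\rr^3$, and $N_V^s/G=L_V/F$. Moreover,
\[
\dim N_V^u\leq m+\tfrac12\dim V .
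\]
\end{lemma}

\begin{proof}
The first part is the argument of Kempf and Ness \cite{KN}. By \eqref{eqmu}, along the flow of $I\xi$ the function $\rho$ has first derivative $-4\mu_I^\xi$ and second derivative $4|\xi|^2$. Let $x\in L_V$. By convexity and the polar decomposition of $G$, the minimum of $\rho$ on $Gx$ is attained at $x$, the orbit meets $L_V$ precisely in $Fx$, and the stabilisers of $x$ in $G$ and in $F$ agree. In particular $GL_V\subset N_V^s$, and $(x,\xi)\mapsto\exp(i\xi)x$ identifies $L_V\times\mathfrak f$ with $GL_V$.

Conversely, let $x\in N_V^s$. As $\rho$ is proper, it attains a minimum on $\overline{Gx}$, at a point $x_0\neq0$. Then $\mu_I(x_0)=0$, so $x_0\in L_V$. The orbit $Gx_0$ has the maximal dimension $3$, so it cannot lie in the boundary of $Gx$. Hence $x\in Gx_0$. Since the stabilisers on $N_V^s$ are finite, $\nu$ is a submersion there.

By the Hilbert--Mumford criterion, $N_V^u=G\cdot\big(N_V\cap(Y_+\times V_+)\big)$. The vector space $V_+$ has dimension $\frac12\dim V$. The map $\nu_V$ is not constant on it, because $V_+$ contains a non-zero $v\in V_1$. Hence $N_V\cap(Y_+\times V_+)$ has dimension at most $m+\frac12\dim V-1$. It is invariant under a Borel subgroup, so applying $G$ raises its dimension by at most one.
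\end{proof}

For $V=V_1$ the lemma gives
\begin{equation}\label{dimN1}
\dim N_{V_1}\leq\max(2m-1,\,m+1)=2m-1 .
\end{equation}
From now on $V=W$, and we drop the index. We regard $N$ as the subscheme defined by the three equations $\nu=0$.

\begin{lemma}\label{normal}
The scheme $N$ is normal of pure dimension $2m+3$, and $N^u$ has codimension at least $2$ in it.
\end{lemma}

\begin{proof}
Every component of $N$ has dimension at least $2m+3$, whereas $\dim N^u\leq m+3$. So $N^s$ is dense, and its complement has codimension at least $m\geq2$. Thus $N$ is a complete intersection in the Cohen--Macaulay variety $Y\times W$ and is smooth in codimension one. Serre's criterion applies.
\end{proof}

In particular $L$ is not empty. By \eqref{ynonzero} the set $L_1=L\cap\{\rho=1\}$ is a closed manifold. By $3$-Sasakian reduction \cite{BGM},
\[
S=L_1/F
\]
is a compact $3$-Sasakian orbifold of dimension $4m-1$. Its cone is the hyperk\"ahler quotient $X^\circ=L/F$, which equals $N^s/G$ as a complex orbifold (cf.\ \cite{HKLR}).

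\begin{prop}\label{nosym}
The holomorphic functions of degree $d$ on $X^\circ$ are the elements of $\OO(N)^G_d$. There are none of degree $2$ other than zero. Hence $S$ has no non-zero infinitesimal automorphism.
\end{prop}

\begin{proof}
Such a function pulls back to a $G$-invariant holomorphic function on $N^s$. By lemma \ref{normal} it extends to $N$. Being homogeneous, it is regular. As $G$ is reductive, an element of $\OO(N)_2^G$ lifts to an invariant in
\[
\OO(Y\times W)_2=A_2\oplus(A_1\otimes W^*)\oplus\Sym^2W^* .
\]
The first two summands contain no invariants by (c). Neither does the third, since $V_1$ and $V_3$ are non-isomorphic irreducible symplectic modules. Finally, an infinitesimal automorphism $\xi$ of $S$ is determined by the function $\nu^\xi$, which has degree $2$.
\end{proof}

We turn to the fundamental group. Define
\[
q\colon Y^\circ\times V_1\to V_2,\qquad q(y,v)=-\nu_Y(y)-v^2,
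\]
so that the equation of $N$ reads $h(f)=q(y,v)$. Set
\begin{align*}
B&=\{(y,v)\in Y^\circ\times V_1:\ q(y,v)\neq0\},\\
D&=\{(y,v)\in B:\ \Delta(q(y,v))=0\},\\
U&=\{(y,v,f)\in B\times V_3:\ h(f)=q(y,v)\}.
\end{align*}
Then $U$ is open in $N$. By lemma \ref{hess} the projection $\pi\colon U\to B$ is a surjective submersion of smooth varieties, and it is a bundle with fibre $\cc^*$ over $B\setminus D$. By (a) the set $D$ is a proper subvariety of $B$.

\begin{lemma}\label{codim}
The complement of $B$ in $Y^\circ\times V_1$ has codimension at least $3$. The complement of $U$ in $N$ has codimension at least $2$.
\end{lemma}

\begin{proof}
The first complement lies in $N_{V_1}$, so \eqref{dimN1} applies. The second one consists of the points with $y=0$, which lie in $N^u$ by \eqref{ynonzero}, and of a subset of $N_{V_1}\times h^{-1}(0)$. The latter has dimension at most $2m+1$.
\end{proof}

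\begin{prop}\label{pi1}
The manifold $L_1$ is connected and simply-connected. Hence $S$ is connected and has trivial orbifold fundamental group.
\end{prop}

\begin{proof}
The manifolds $L_1$ and $N^s$ are homotopy equivalent. The smooth varieties $N^s$ and $U$ differ by subsets of codimension at least $2$. So it suffices to treat $U$.

As $P$ is simply-connected, so is $B$, by lemma \ref{codim}. The set $U'=\pi^{-1}(B\setminus D)$ is connected and dense in $U$. Thus $U$ is connected, and $\pi_1(U')\to\pi_1(U)$ is surjective. Consider the exact sequence
\[
\pi_1(\cc^*)\longrightarrow\pi_1(U')\longrightarrow\pi_1(B\setminus D)\longrightarrow1 .
\]
The last group is normally generated by the boundaries of small discs transversal to $D$. Since $\pi$ is a surjective submersion, these discs lift to $U$. So $\pi_1(U')$ is normally generated by loops which bound in $U$ together with a loop in one fibre over $B\setminus D$.

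It remains to contract this last loop. By (a) and the action of $G\times\cc^*$ there is $y_0\in Y^\circ$ with $\nu_Y(y_0)=\alpha^2-\beta^2$. Then
\[
q(y_0,t\beta)=-\alpha^2+(1-t^2)\beta^2=q_s\qquad\text{with } s=1-t^2 .
\]
Near $t=1$ the function $s$ is a local coordinate. The preimage under $\pi$ of the disc $\{|s|<\varepsilon\}$ is simply-connected by lemma \ref{hess}(4), and it contains fibres over $B\setminus D$. Hence $\pi_1(U)=1$.

As $F$ is connected, the orbifold fundamental group of $S$ is a quotient of $\pi_1(L_1)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{theoB}]
Take $Y=Y_2$ if $n=1$ and $Y=V_{2n+1}$ if $n\geq2$. By proposition \ref{examples} these cones are admissible with $m=n+1$. The orbifold $M=S/R$ is compact and Positive Quaternion K\"ahler of dimension $4n$. Since $R$ is connected, proposition \ref{pi1} shows that its orbifold fundamental group is trivial. By proposition \ref{nosym} it has no non-zero Killing field. Its isometry group is compact, hence finite.
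\end{proof}

\section{The smooth examples and the proof of theorem A}\label{sec4}

Let $k$ be a positive multiple of $3$ and let $Y=Y_k$, so that $m=2$. We write $S_k$ for the orbifold $S$ of the previous section.

\begin{lemma}\label{free}
Every $(y,w)\in L$ has $y\neq0$ and $w\neq0$, and $F$ acts freely on $L$. Thus $S_k$ is a manifold.
\end{lemma}

\begin{proof}
The first claim follows from lemma \ref{dim16}, applied to $W$ and to $Y_k$. The weights of $T_F$ on $W$ are $\pm1$ and $\pm3$. So a non-trivial element $g\in F$ which fixes $w\neq0$ has order $3$. If $g$ also fixed $y$, then $(g,1)$ would be conjugate into $C_-$ or $C_+$. But $a\equiv b\equiv1 \pmod 3$, so the elements of order $3$ in these circles have the form $(z,z)$.
\end{proof}

By proposition \ref{nosym}, the affine variety which theorem \ref{facts} attaches to $S_k$ is $X_k=\Spec\OO(N)^G$.

\begin{prop}\label{b2}
The group $\Cl(X_k)$ is a torsion group, and $S_k$ is a rational homology sphere.
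\end{prop}

\begin{proof}
By theorem \ref{facts} and Poincar\'e duality the second claim follows from the first.

\smallskip
\textbf{Step 1.} The map $N^s\to X_k\setminus\{0\}$ is a principal $G$-bundle, and $\Cl(N^s)=\Cl(N)$. Suppose that a divisor on $X_k$ pulls back to the divisor of a rational function $\varphi$. The units of $\OO(N)$ are constant and $G$ has no non-trivial characters. So $\varphi$ is $G$-invariant and descends to $X_k$. Therefore $\Cl(X_k)$ injects into $\Cl(N)$, which equals $\Cl(U)$ by lemma \ref{codim}.

\smallskip
\textbf{Step 2.} We show that $\pi^{-1}(D)$ is irreducible. By lemma \ref{hess}(3) it is a bundle of affine lines over
\[
\widetilde D=\{(y,v,v')\in Y^\circ\times V_1\times V_1:\ v'\neq0,\ \nu_Y(y)+v^2+v'^2=0\}.
\]
This is an unramified double cover of $D$, so it has pure dimension $5$. In the coordinates $z_\pm=v\pm iv'$ its equation is
\[
z_+z_-=-\nu_Y(y).
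\]
Over the set where $\Delta(\nu_Y(y))\neq0$, the solutions form a $\cc^*$-bundle over the double cover given by the orderings of the two roots of $\nu_Y(y)$. This cover is irreducible. Otherwise $\Delta\circ\nu_Y$ would have a rational square root. By normality the root would lie in $A_2^G$, contradicting (c).

The rest of $\widetilde D$ has dimension at most $4$. Indeed, over a point of the hypersurface $\{\Delta\circ\nu_Y=0\}$ with $\nu_Y(y)\neq0$ the solutions form a curve. Over a point with $\nu_Y(y)=0$ they form a surface. Now $G$ has no fixed point on $Y^\circ$ and no one-dimensional orbit on an affine variety. So $d\nu_Y$ has rank at least $2$ on $Y^\circ$, and $\dim\nu_Y^{-1}(0)\leq2$. Hence $\widetilde D$ is irreducible.

\smallskip
\textbf{Step 3.} The generic fibre of $\pi$ becomes isomorphic to the multiplicative group over a finite extension of the function field of $B$. So its Picard group is a torsion group. Consequently, $\Cl(U)\otimes\qq$ is spanned by the prime divisors which do not dominate $B$.

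As $\pi$ is smooth, each of these is a component of $\pi^{-1}(D')$ for a prime divisor $D'\subset B$. This preimage is irreducible: for $D'=D$ by step 2, and otherwise because its general fibre is $\cc^*$. Thus $\Cl(U)\otimes\qq$ is spanned by the image of $\Cl(B)=\Cl(Y_k)$. The latter is a torsion group by theorem \ref{facts}, since $P_k$ is $2$-connected.
\end{proof}

\begin{prop}\label{torsion}
Let $p$ be an odd prime dividing $k$ and let $\zeta=e^{2\pi i/p}\in T_R$. The fixed-point set of $\zeta$ on $S_k$ is non-empty and disconnected.
\end{prop}

\begin{proof}
A fixed point is represented by $x=(y,w)\in L_1$ with $(g,\zeta)x=x$ for some $g\in F$. Since $F$ acts freely, $g$ is unique and $g^p=1$. As $(g,\zeta)$ fixes $y\neq0$, it is conjugate into $C_-$ or $C_+$. Because $a\equiv b\equiv1\pmod p$, the elements of order $p$ in both circles have the form $(z,z)$. So $g$ is conjugate to $\zeta\in T_F$. Put $\gamma=(\zeta,\zeta)\in T_F\times T_R$. The centraliser of $\zeta$ in $F$ is $T_F$, whence the fixed-point set is $L_1^\gamma/T_F$. It suffices to show that $L_1^\gamma$ is non-empty and disconnected.

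Let $y\neq0$ be fixed by $\gamma$. The identity component of its isotropy group is a circle containing $\gamma$. So it lies in the centraliser $T_F\times T_R$ of $\gamma$, and it is the image of $C_-$ or $C_+$ under the Weyl group. The circles $\{(z,z^{-1})\}$ and $\{(z^a,z^{-b})\}$ do not contain $\gamma$. (For the second one use $a+b=2$.) Hence
\[
P_k^\gamma=P_k^{C_-}\sqcup P_k^{C_+},
\]
and both parts are non-empty.

On $W$ the element $\gamma$ has the eigenvalues $1,\zeta^{\pm2},\zeta^4$. So $W^\gamma$ is the space on which $T_F$ has weight $-1$, and it is fixed by $C_-$. We may assume that it consists of the vectors $w=(3s\alpha^2\beta,\,t\alpha)$ with $s,t\in\cc$. By lemma \ref{slope}, the form $\mu_I(w)$ vanishes on $\tau^\perp$, and we have
\[
\mu_I^\tau(w)=-\tfrac12|w|^2,\qquad \nu_W(w)=(t^2-s^2)\,\alpha^2 .
\]
If $y$ is fixed by $C_-$, then $\mu_I^\tau(y)<0$ as well, so $(y,w)\notin L$. If $y$ is fixed by $C_+$, then $\nu_Y(y)=0$, the form $\mu_I(y)$ vanishes on $\tau^\perp$, and $\mu_I^\tau(y)=\frac12|b/a|\,|y|^2$ because $ab<0$. In this case $(y,w)\in L$ if and only if
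\[
|w|^2=|b/a|\,|y|^2\qquad\text{and}\qquad t=\pm s .
\]
Thus $L_1^\gamma$ is the product of $P_k^{C_+}$ with two disjoint circles.
\end{proof}

\begin{proof}[Proof of theorem \ref{theoA}]
By lemma \ref{free} and propositions \ref{pi1} and \ref{b2}, the space $S_k$ is a closed simply-connected $3$-Sasakian $7$-manifold and a rational homology sphere. By proposition \ref{nosym} it has no non-zero infinitesimal automorphism. In particular it is not the round sphere, and theorem \ref{facts} gives $\dim\Isom(S_k)=3$.

Let $p$ be an odd prime dividing $k$. If $H^*(S_k;\zz)$ had no $p$-torsion, then $S_k$ would be a $\zz_p$-homology sphere. By Smith theory \cite[Chapter III]{Br}, the fixed-point set of $\zeta$ would be empty or a $\zz_p$-homology sphere of odd dimension, hence connected. This contradicts proposition \ref{torsion}.

A closed manifold has torsion at finitely many primes only. So the manifolds $S_{3p}$, for $p$ an odd prime, realise infinitely many homotopy types.
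\end{proof}

\section{Proof of theorem C}\label{sec5}

By theorem \ref{facts}, the vertex of $X_k$ is an isolated symplectic singularity of dimension $4$ with link $S_k$. Its local fundamental group is $\pi_1(S_k)=1$, and it is $\qq$-factorial by proposition \ref{b2}. Isomorphic germs have homotopy equivalent links. So theorem \ref{theoA} provides infinitely many isomorphism classes.

Suppose that a circle acts on the germ $(X_k,0)$ by holomorphic maps preserving the symplectic form, and let $\xi$ be the generating vector field. The punctured germ is simply-connected, so $\xi$ has a holomorphic Hamiltonian $\varphi$ there. By normality $\varphi$ extends over the vertex, and we may assume $\varphi(0)=0$.

We have $\OO(X_k)_2=0$ by proposition \ref{nosym}. Also $\OO(X_k)_1=0$, since $A_1=0$ and $W^G=0$. Hence the expansion of $\varphi$ starts in degree at least $3$. The Poisson bracket has degree $-2$, so $\xi=\{\varphi,\cdot\,\}$ strictly raises degrees. It therefore acts nilpotently on each finite-dimensional quotient $\OO/\mathfrak m^j$ of the local ring. As the generator of a circle action it also acts semisimply on these quotients. Thus $\xi=0$, and the action is trivial. \qed

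\end{document}
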